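\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{intro-theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathbb H}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\db}{\bar\partial}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\sltwo}{\mathfrak{sl}_2}

\begin{document}

\title{Cup products and perverse filtrations for Lagrangian fibrations: forms, polyvectors, and sheaves}
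\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We show that the perverse filtration of a Lagrangian fibration over a smooth base is compatible with the cup product, and that this compatibility already holds in the derived category of sheaves on the base. No compactness is assumed and the total space may be an orbifold, so the result applies to Hitchin fibrations for arbitrary reductive groups. We also show that the filtration has a multiplicative splitting on the direct images of the sheaves of holomorphic forms and, for projective or conical fibrations, on rational cohomology.
\end{abstract}

\section{Introduction}

If $f:M\to B$ is a fiber bundle, the cohomology of $M$ carries the Leray filtration, and the cup product of classes of filtrations $i$ and $j$ has filtration $i+j$. The reason is sheaf theoretic. The filtration comes from the truncations $\tau_{\le i}Rf_*\Q$, the cup product comes from a morphism $Rf_*\Q\otimes Rf_*\Q\to Rf_*\Q$, and a tensor product of complexes living in degrees $\le i$ and $\le j$ lives in degrees $\le i+j$.

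For a projective map of complex manifolds with singular fibers, the filtration that interacts well with duality and Hodge theory is the \emph{perverse} Leray filtration. Letting $n=\dim_\C B$, we index it by
$$\mc P_i={}^p\tau_{\le n+i}Rf_*\Q_M,\qquad P_iH^*(M;\Q)=\operatorname{im}\bigl(\H^*(B;\mc P_i)\to H^*(M;\Q)\bigr),$$
so that it agrees with the Leray filtration when $f$ is a submersion. The argument with truncations now gives only $P_i\cup P_j\subset P_{i+j+n}$. One calls the filtration \emph{multiplicative} if $P_i\cup P_j\subset P_{i+j}$. This often fails. For the blowup of a point in $\mathbb P^3$, the exceptional divisor lies in $P_{-1}$, but its square does not even lie in $P_0$.

Multiplicativity became a central question with the $P=W$ conjecture of de Cataldo, Hausel, and Migliorini \cite{dCHM}, which identifies the perverse filtration of the Hitchin fibration with a weight filtration and so predicts that it is multiplicative. For $GL_r$, de Cataldo, Maulik, and Shen \cite{dCMS} showed that the conjecture is equivalent to this prediction. The Hitchin fibration is a \emph{Lagrangian fibration} of a holomorphic symplectic manifold, and multiplicativity has been established for several classes of Lagrangian fibrations, each by a method special to the class. Zhang \cite{Zh} treated certain Hilbert schemes of elliptic surfaces. Shen and Yin \cite{SY} treated the cohomology of projective irreducible symplectic manifolds, using the Lie algebra of Looijenga, Lunts, and Verbitsky. Maulik and Shen \cite{MS} and Hausel, Mellit, Minets, and Schiffmann \cite{HMMS} proved $P=W$ for $GL_r$, using that the cohomology is generated by tautological classes. Maulik, Shen, and Yin \cite{MSY} proved multiplicativity at the level of sheaves for abelian fibrations that have a dual fibration and a suitable Fourier transform, such as families of compactified Jacobians. To our knowledge, the question has remained open for general Lagrangian fibrations, and in particular for the Hitchin fibrations of general reductive groups, where these tools are not available.

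The purpose of this paper is to answer it: the perverse filtration of every Lagrangian fibration, in the sense of Definition \ref{D: lag}, is multiplicative at the level of sheaves.

Our strategy resembles Friedman and McClure's comparison of the cup and intersection products on pseudomanifolds \cite{FM}. They sheafify the products and observe that cochains and chains give two models for a single object of the derived category, which can be recognized by truncation conditions. Poincar\'e duality is the isomorphism between the models, and it carries products from one to the other. In our setting the perverse filtration comes from truncating a complex of differential forms that has no product. Cap product with a holomorphic fundamental class turns it into a complex of polyvector fields that does have one. We use this to construct a new cochain model for $Rf_*\C$ with a visibly multiplicative filtration, and we then recognize that filtration as the perverse one.

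Here is a summary of the contents and the main statements.

\paragraph{Preliminary material.} Section \ref{S: background} fixes conventions and states the results of Saito that we need. These provide, for each relatively ample class, canonical decompositions
$$Rf_*\Omega^k_M=\bigoplus_i\mc G^k_i,$$
where $\mc G^k_i$ is a Hodge-graded piece of the summand of $Rf_*\C$ of perverse filtration $i$.

\paragraph{Sheaf complexes and duality.} Section \ref{S: complexes} introduces three complexes of modules over $\Sym T_B$ and the isomorphisms among them.

\paragraph{The wedge product.} In Section \ref{S: wedge} we transport the product of polyvector fields to forms and obtain the following.

\begin{intro-theorem}[Theorem \ref{T: wedge}]
For a projective Lagrangian fibration, the wedge product takes $\mc G^k_i\otimes^L\mc G^l_j$ to $\mc G^{k+l}_{i+j}$. Its components in all other summands vanish.
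\end{intro-theorem}

\paragraph{The cup product.} When $B$ is not compact, the sheaves $Rf_*\Omega^k_M$ do not determine the cup product, and more work is required. This is carried out in Section \ref{S: cup}, which contains our main result.

\begin{intro-theorem}[Theorem \ref{T: MAIN}]
Let $f:M\to B$ be a Lagrangian fibration. For all $i$ and $j$, the cup product $\mc P_i\otimes\mc P_j\to Rf_*\Q_M$ factors through $\mc P_{i+j}$. With complex coefficients, the $\mc P_i$ are represented by a multiplicative filtration on a sheaf of commutative differential graded algebras.
\end{intro-theorem}

It follows that the perverse filtration is multiplicative on the cohomology of $M$, of the preimage of any open set, and of every fiber (Corollary \ref{C: base change}). Combined with \cite{dCMS}, this also gives another proof of the known $P=W$ theorem for $GL_r$.

\paragraph{Splittings.} In Section \ref{S: split} we show that in the cases of most interest the filtration comes from a grading of the cohomology ring.

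\begin{intro-theorem}[Theorem \ref{T: split}]
Let $f$ be a projective Lagrangian fibration with $M$ and $B$ quasi-projective. Suppose $H^*(M;\Q)$ injects into the cohomology of a complete algebraic subset of $M$. Then $H^*(M;\Q)=\bigoplus_iH_i$, with $P_i=\bigoplus_{j\le i}H_j$ and $H_i\cup H_j\subset H_{i+j}$.
\end{intro-theorem}

The hypothesis holds for Hitchin fibrations, the complete subset being the nilpotent cone.

\paragraph{Appendix.} The appendix recalls Deligne's canonical splitting of a filtration by means of a Lefschetz operator and proves that it is functorial.

\paragraph{A note about what is not proved.} We obtain a multiplicative \emph{filtration} of the constructible complex $Rf_*\Q$, but a multiplicative \emph{splitting} only in the two forms just stated. We do not know whether $Rf_*\Q$ itself always splits multiplicatively. We also do not identify the perverse filtration with a weight filtration in any new case.

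\paragraph{Other related work.} The closest precedent for Sections \ref{S: complexes} and \ref{S: wedge} is the work of Schnell \cite{Sch}, building on conjectures of Shen and Yin \cite{SY2}. He studies the complexes $\mc G^k_i$ through the same modules over $\Sym T_B$ and proves a relative hard Lefschetz theorem for the symplectic form. We owe that point of view to him, though we do not use his theorems. The use of derivations to show that a grading is multiplicative is familiar from \cite{LL,SY}. Bae, Maulik, Shen, and Yin \cite{BMSY} construct multiplicative splittings for Beauville--Mukai systems with irreducible curve class. They also give non-Lagrangian compactified Jacobian fibrations whose perverse filtration is multiplicative but has no multiplicative splitting.

\section{Conventions and some background}\label{S: background}

Sheaves are taken in the classical topology. On an orbifold, forms and polyvector fields are the invariant ones in charts, while cohomology and projectivity refer to the underlying complex space. We write $\tau_{\le a}$ for the subcomplex consisting of everything in degrees $<a$ and the cocycles in degree $a$. Perverse truncations are normalized so that $\Q_B[n]$ is perverse.

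\paragraph{Signs.} We follow the Koszul rule. Forms of type $(k,q)$, and $(0,q)$-forms with values in $\Lambda^kT_M$, have parity $k+q$. We allow morphisms in derived categories to shift degrees by even integers and to shift filtrations and weights, and we usually omit such shifts from the notation.

\subsection{Lagrangian fibrations}

Let $M$ be a connected complex orbifold of dimension $2n$ with a holomorphic symplectic form and corresponding Poisson bivector $\pi$. Let $B$ be a complex manifold of dimension $n$.

\begin{definition}\label{D: lag}
A \emph{Lagrangian fibration} is a proper surjective holomorphic map $f:M\to B$, projective locally over $B$, such that the pullbacks of any two local holomorphic functions on $B$ Poisson commute.
\end{definition}

The last condition says that the smooth fibers are Lagrangian. Given local coordinates $t_1,\dots,t_n$ on $B$, we write $t_j$ also for $f^*t_j$ and let $X_j=\pi(dt_j,\cdot)$. Then
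\begin{equation}\label{E: commute}
X_j(t_k)=0,\qquad [X_j,X_k]=0,
\end{equation}
and $X_j$ preserves $\pi$. We let $S=\Sym T_B$, and we denote the vector field $\partial/\partial t_j$ by $y_j$ when it is regarded as a section of $S$ and by $\theta_j$ when it is regarded as a section of $\Lambda T_B$.

Let $\mc E=\bigoplus\mc E^{k,q}$ be the direct image under $f$ of the smooth complex forms on $M$. With the differential $d=\partial+\db$ it represents the algebra $Rf_*\C$, and with the differential $\db$ it represents the algebra $\bigoplus_kRf_*\Omega^k_M$. Its Hodge filtration is $F^p=\mc E^{\ge p,*}$. On $\mc E$ we have the contractions $\iota_j=\iota_{X_j}$ and the Lie derivatives $L_j=[\partial,\iota_j]$. As $X_j$ is holomorphic, $[\db,\iota_j]=0$, and by \eqref{E: commute} the operators $\iota_j$, $L_j$, and $dt_j\wedge$ all commute with one another in the graded sense.

\subsection{The filtered direct image}\label{S: saito}

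The direct image of the right $\mc D$-module $\omega_M$ is represented by $\mc M=\mc E\otimes_{\mc O_B}\mc D_B[2n]$, with differential
$$x\otimes R\longmapsto dx\otimes R+\sum_jdt_j\wedge x\otimes\frac{\partial}{\partial t_j}R.$$
It is filtered by letting $F_m\mc M$ be spanned by the products of $\mc E^{k,q}$ with operators of order $\le m+k$. The de Rham functor $\DR=\cdot\otimes^L_{\mc D_B}\mc O_B$ takes $\mc M$ to $\mc E[2n]$ with its Hodge filtration. On associated graded objects $\DR$ becomes $\cdot\otimes^L_S\mc O_B$; see \cite{La} and \cite[Section 2]{Sa}.

\begin{theorem}[Saito {\cite[Theorem 5.3.1]{Sa}}]\label{T: Saito}
Suppose $f$ is projective. Let $\eta$ be a closed $(1,1)$-form representing the first Chern class of a relatively ample line bundle, and let $\mc M_a=\mc H^a(\mc M)$.
\begin{enumerate}
\item The filtered complex $\mc M$ is strict, and $\DR\mc M_a={}^p\mc H^{2n+a}(Rf_*\C)$.
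\item For $a\ge0$, multiplication by $\eta^a$ is an isomorphism $\mc M_{-a}\to\mc M_a$ of filtered modules, up to a shift of the filtration.
\item $\mc M\cong\bigoplus_a\mc M_a[-a]$ in the filtered derived category.
\end{enumerate}
\end{theorem}

The third statement follows from the first two by Deligne's criterion \cite{De68}. When $M$ is an orbifold, one applies Saito's theorem to the constant Hodge module on the underlying space, which is its intersection complex. On a chart $U\to U/G$ this module is the invariant part of the direct image of $\omega_U$, so its direct image to $B$ is computed by invariant forms, as above.

Multiplication by $\eta$ has components $\mc M_a[-a]\to\mc M_b[-b+2]$ only for $b\le a+2$, and the Lefschetz decomposition completes its leading part to an $\sltwo$-triple. By Lemma \ref{L: adapted} there is therefore a unique decomposition of $\mc M$ that splits the truncation filtration and is \emph{adapted} to $\eta$ in the sense of the appendix. We always use this one. Applying $\DR$ and setting $i=a+n$, we obtain decompositions
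\begin{equation}\label{E: decomp}
(\mc E,F)=\bigoplus_i(\mc E_i,F),\qquad Rf_*\Omega^k_M=\bigoplus_i\mc G^k_i.
\end{equation}
The first is in the filtered derived category of sheaves of vector spaces and satisfies $\bigoplus_{j\le i}\mc E_j=\mc P_i\otimes\C$. The second is its associated graded and holds in the derived category of $\mc O_B$-modules.

\section{Three sheaf complexes and duality}\label{S: complexes}

For a complex $\mc N$ of $S$-modules, let $\Kos(\mc N)=\Lambda T_B\otimes_{\mc O_B}\mc N$ be the Koszul complex. Here $\theta_j$ has degree $-1$, and the differential is that of $\mc N$ plus $\sum y_j\,\partial/\partial\theta_j$. This complex represents $\mc N\otimes^L_S\mc O_B$. We give both $y_j$ and $\theta_j$ \emph{weight} $1$. All the differentials below are independent of the coordinates used to write them.

\subsection{The complex of forms}

The associated graded of $\mc M$ is
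$$\gr\mc M=\Bigl(\mc E\otimes_{\mc O_B}S[2n],\ \db+\sum y_j\,dt_j\wedge\Bigr).$$
By Theorem \ref{T: Saito}, the adapted decomposition induces a splitting of the filtration of $\gr\mc M$ by its ordinary truncations. This does not immediately say anything about products, because the differential of $\gr\mc M$ is not a derivation.

\subsection{The complex of polyvector fields}

Let $\mc T=\bigoplus\mc T^{k,q}$ be the direct image of the $(0,q)$-forms with values in $\Lambda^kT_M$, with differential $\db$. We give $\mc T^{k,q}$ degree $q-k$ and weight $k$. Define
$$\mc C=\Bigl(\mc T\otimes_{\mc O_B}S,\ \db+\sum y_j\,\iota_{dt_j}\Bigr).$$
Contraction with a $1$-form is a derivation, so $\mc C$ and $\Kos(\mc C)$ are sheaves of commutative differential graded algebras. Their differentials preserve weight, and the part of $\mc C$ of weight $p$ lies in degrees $\ge-p$. Setting $y=\theta=0$ gives a quasi-isomorphism of algebras $\Kos(\mc C)\to\mc T$.

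The role of the fundamental class is played by the nowhere vanishing polyvector field $\Gamma=\pi^n/n!$. Define the cap product $c:\Omega_M^{2n-k}\to\Lambda^kT_M$ by
$$c(\alpha_1\wedge\dots\wedge\alpha_l)=\iota_{\alpha_1}\cdots\iota_{\alpha_l}\Gamma,$$
and extend it linearly over the forms of type $(0,*)$.

\begin{proposition}\label{P: duality}
The cap product is an isomorphism $\gr\mc M\to\mc C$ of complexes of $S$-modules. It takes multiplication by $\eta$ to an even derivation $e$.
\end{proposition}
\begin{proof}
The map $c$ is a holomorphic bundle isomorphism that preserves parity, and $c(\alpha\wedge x)=\iota_\alpha c(x)$ for each $(1,0)$-form $\alpha$. This gives the first statement. If locally $\eta=\sum\beta_m\wedge\alpha_m$, with $\beta_m$ of type $(0,1)$ and $\alpha_m$ of type $(1,0)$, then $e=\sum\beta_m\wedge\iota_{\alpha_m}$.
\end{proof}

\subsection{The Cartan complex}

Now give $\mc E^{k,q}$ degree $q-k$ and weight $k$, and define
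$$\mc C'=\Bigl(\mc E\otimes_{\mc O_B}S,\ \db-\sum y_j\,\iota_j\Bigr).$$
This is a holomorphic Cartan complex for the flows of the $X_j$. Again $\Kos(\mc C')\to(\mc E,\db)$ is a quasi-isomorphism of algebras.

Let $\rho$ be any nondegenerate holomorphic bivector field such that $\rho(dt_j,\cdot)=X_j$ in every chart; for example, $\rho=\pi$. The map $\alpha\mapsto\rho(\alpha,\cdot)$ extends to an isomorphism of algebras $s_\rho:\mc E\to\mc T$. Since $\rho(\alpha,dt_j)=-\alpha(X_j)$, we have
\begin{equation}\label{E: s}
s_\rho\circ(-\iota_j)=\iota_{dt_j}\circ s_\rho .
\end{equation}
So $s_\rho$ is also an isomorphism $\mc C'\to\mc C$. Note that $\mc C'$ does not depend on $\rho$.

\section{Compatibility of the wedge products}\label{S: wedge}

Throughout this section $f$ is projective and $\eta$ is fixed. We work in the derived category of $\mc O_B$-modules. Let $\mc T^k=Rf_*\Lambda^kT_M$ be the part of $\mc T$ of weight $k$. Transporting \eqref{E: decomp} by duality, we define a grading $\mc T=\bigoplus_a\mc T_a$ by
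\begin{equation}\label{E: T grading}
\mc T^k_a=c\bigl(\mc G^{2n-k}_{a+n}\bigr).
\end{equation}
By Proposition \ref{P: duality}, this grading is adapted to $e$, and the inclusion of $\bigoplus_{b\le a}\mc T_b$ into $\mc T$ is represented by $\Kos(\tau_{\le a}\mc C)\to\mc T$.

\begin{proposition}\label{P: polyvector}
The product $\mu:\mc T\otimes^L\mc T\to\mc T$ takes $\mc T_a\otimes^L\mc T_b$ to $\mc T_{a+b}$.
\end{proposition}
\begin{proof}
Since $\mc C$ is a differential graded algebra, we have
$$\Kos(\tau_{\le a}\mc C)\cdot\Kos(\tau_{\le b}\mc C)\subset\Kos(\tau_{\le a+b}\mc C).$$
So $\mu$ has no components that raise the grading. Since $e$ is a derivation, $\mu\circ(e\otimes1+1\otimes e)=e\circ\mu$. The tensor product grading is adapted to $e\otimes1+1\otimes e$, so $\mu$ is homogeneous by part (2) of Lemma \ref{L: adapted}.
\end{proof}

So far we have used only that the canonical bundle of $M$ is trivial. The Lagrangian condition enters in the next lemma.

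\begin{lemma}\label{L: rho}
There is a holomorphic bivector field $\rho\in\H^0(B;\mc T^2_{-1})\subset H^0(M;\Lambda^2T_M)$ such that $\rho^n=\pi^n$ and $\rho(dt_j,\cdot)=X_j$ in every chart.
\end{lemma}
\begin{proof}
Here we number the cohomology of $\mc T^2$ by the Dolbeault degree $q$. By \eqref{E: commute}, each $X_j$ is a cocycle of degree $-1$ in $\mc C$. The differential of $\pi$ in $\mc C$ is $\sum y_jX_j$. Hence
$$\pi-\sum\theta_jX_j$$
is a globally defined cocycle of $\Kos(\tau_{\le-1}\mc C)$, and it maps to $\pi$ in $\mc T$. So $\pi$ has no component in $\mc T_a$ with $a\ge0$.

The part of $\mc C$ of weight $p$ lies in degrees $\ge-p$. Thus the weight $2$ part of $\Kos(\tau_{\le a}\mc C)$ vanishes for $a<-2$, and for $a=-2$ it is the sheaf of holomorphic bivector fields killed by all $\iota_{dt_j}$. It follows that $\pi=\rho+\beta$, where $\rho$ has grading $-1$ and $\iota_{dt_j}\beta=0$ for all $j$. In particular, $\rho(dt_j,\cdot)=X_j$.

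On the dense open set where $f$ is a submersion, the $X_j$ form a frame of the vertical tangent bundle. Complete it locally by vector fields $Y_j$ with $dt_k(Y_j)=\delta_{jk}$. Each of $\pi$ and $\rho$ is the sum of $\sum Y_j\wedge X_j$ and a bivector in the $X_j$ alone, and the latter does not contribute to the $n$th power. So $\rho^n=\pi^n$ on this open set, and hence everywhere.
\end{proof}

The bivector $\rho$ is nondegenerate. We will not need it to be Poisson.

\begin{theorem}\label{T: wedge}
Let $f$ be a projective Lagrangian fibration.
\begin{enumerate}
\item The wedge product takes $\mc G^k_i\otimes^L\mc G^l_j$ to $\mc G^{k+l}_{i+j}$.
\item The weight $k$ part of the map $\Kos(\tau_{\le i-k}\mc C')\to(\mc E,\db)$ represents the inclusion of $\bigoplus_{j\le i}\mc G^k_j$ into $Rf_*\Omega^k_M$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\rho$ be as in Lemma \ref{L: rho}, and let $\mc K=\bigoplus_k Rf_*\Omega_M^k$. Define a second grading on $\mc K$ by
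$$\mc K^k_a=s_\rho^{-1}(\mc T^k_a).$$
It is multiplicative by Proposition \ref{P: polyvector}, and its filtration is given by the $\Kos(\tau_{\le a}\mc C')$ because $s_\rho:\mc C'\to\mc C$ is an isomorphism. So both statements will follow if we show that
\begin{equation}\label{E: two gradings}
\mc G^k_i=\mc K^k_{i-k}.
\end{equation}

Let $\omega=s_\rho^{-1}(\rho)$, a nondegenerate holomorphic $2$-form. Let $L$ be multiplication by $\omega$, and let $H$ act by $k-n$ on $k$-forms. These belong to an $\sltwo$-triple $(L,H,\Lambda)$ of holomorphic endomorphisms of the bundle $\Omega^*_M$, which therefore acts on $\mc K$. Consider also the bundle automorphism $*=c^{-1}s_\rho$. Since $\Gamma=\rho^n/n!$, in a symplectic frame for $\omega$ the map $*$ is constant and commutes with the symplectic group. By the Lefschetz decomposition of the exterior algebra, it is thus a fixed polynomial in $L$, $H$, and $\Lambda$.

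Let $E$ be the endomorphism of $\mc K$ that acts on $\mc K^k_a$ by $2a+k$. It commutes with $H$. Since $\rho$ has grading $-1$ and the grading is multiplicative, $L$ takes $\mc K^k_a$ to $\mc K^{k+2}_{a-1}$, so $E$ also commutes with $L$. Now $\End(\mc K)$ is an $\sltwo$-module on which $H$ is diagonalizable with finitely many eigenvalues, and in such a module a highest weight vector of weight $0$ is invariant. So $E$ commutes with $\Lambda$, and hence with $*$.

As $*$ takes $k$-forms to $(2n-k)$-forms and preserves the eigenvalue $2a+k$, it takes $\mc K^k_a$ onto $\mc K^{2n-k}_{a+k-n}$. On the other hand, it takes $\mc K^k_a$ onto $\mc G^{2n-k}_{a+n}$ by \eqref{E: T grading}. Equating the two gives \eqref{E: two gradings}.
\end{proof}

\section{The cup product at the level of sheaves}\label{S: cup}

Now let $f$ be any Lagrangian fibration. We would like to add the operator $\partial$ to the differential of $\mc C'$, but the sum does not square to zero. The remedy is the one used in equivariant cohomology, which is to replace the Cartan model by the Weil model. We use Kalkman's form of that model \cite{Ka}; see \cite{AC} for Weil algebras of general Lie algebroids.

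\subsection{The Weil algebra}

Over a coordinate chart of $B$, let
$$\mc W=\mc E\otimes\Lambda[\theta_1,\dots,\theta_n]\otimes\C[y_1,\dots,y_n].$$
In $\mc W$ we give forms their usual degree $k+q$, and we give $\theta_j$ degree $1$ and $y_j$ degree $2$. Extend $\partial$ and $\db$ as derivations by $\partial\theta_j=y_j$ and $\partial y_j=\db\theta_j=\db y_j=0$. If two systems of coordinate vector fields are related by $\theta'_i=\sum a_{ij}\theta_j$, we glue by this formula and by its derivative
$$y'_i=\sum(a_{ij}y_j+da_{ij}\,\theta_j).$$
This defines a sheaf of commutative graded algebras $\mc W$ on $B$, on which $\partial$ and $\db$ act.

Extend $\iota_j$ and $L_j$ as derivations that kill all $\theta_k$ and $y_k$. By \eqref{E: commute} they also kill the $\theta_k'$ and $y_k'$, and so $K=\sum\theta_j\iota_j$ is a globally defined nilpotent derivation of degree $0$. Let
$$Q=[K,\partial]=\sum\theta_jL_j-\sum y_j\iota_j.$$
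Then $[K,\db]=[K,Q]=0$, so
$$D=\db+\partial+Q=e^K(\db+\partial)e^{-K}$$
is a derivation of square zero. We equip $\mc W$ with the differential $D$.

Let $\mc W_p$ be spanned by the products of forms of type $(k,q)$ with monomials containing $m$ factors $y$ and any number of factors $\theta$, where $k+m=p$. This grading is independent of coordinates. We have $D=D_0+\partial$, where $D_0=\db+Q$ preserves $p$ and $\partial$ raises $p$ by one. Thus $D_0^2=0$ and $[D_0,\partial]=0$.

\begin{definition}
Let
$$\mc W_{\le i}=\bigoplus_p\tau_{\le p+i}(\mc W_p,D_0)\subset\mc W.$$
\end{definition}

This is Deligne's d\'ecalage \cite[1.3.3]{De71} of the filtration by $p$. Each $\mc W_{\le i}$ is a subcomplex for $D$, because $\partial$ raises both $p$ and the degree by one and anticommutes with $D_0$. Since $D_0$ is a derivation,
\begin{equation}\label{E: mult}
\mc W_{\le i}\cdot\mc W_{\le j}\subset\mc W_{\le i+j}.
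\end{equation}
It remains to identify these subcomplexes.

\subsection{The Hodge filtration}

Let $I\subset\mc W$ be the ideal generated by the $\theta_j$, with $I^r=\mc W$ for $r\le0$. Define
$$F^w\mc W=\bigoplus_p\bigl(I^{w-p}\cap\mc W_p\bigr).$$
The operator $D_0$ preserves each $I^r$, and $\partial I^r\subset I^{r-1}$. So $F$ is a filtration by subcomplexes. We have $F^0\mc W=\mc W$, and $F^w\mc W$ vanishes in degrees $<w$.

Modulo $I$, the $y_j$ transform as vector fields. Writing $\mc C'_p$ for the weight $p$ part of $\mc C'$, we therefore have
\begin{equation}\label{E: grI}
\gr^r_I(\mc W_p,D_0)=\Lambda^rT_B\otimes\mc C'_p[-2p-r].
\end{equation}
On $\gr_F\mc W$ the differential $D$ induces $\db-\sum y_j\iota_j+\sum y_j\,\partial/\partial\theta_j$. So $\gr_F^w\mc W$ is the weight $w$ part of $\Kos(\mc C')$, shifted by $[-2w]$. Consequently the map
$$\mc W\longrightarrow(\mc E,d)$$
that sets $\theta=y=0$ is a filtered quasi-isomorphism of differential graded algebras. In particular, $\mc W$ represents $Rf_*\C$ with its cup product.

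To compute $\gr_F\mc W_{\le i}$ we need to know that truncation commutes with passage to the associated graded. This is the content of the next lemma. Its proof is modeled on a standard proof of the Bogomolov--Tian--Todorov theorem; compare \cite{KKP}.

\begin{lemma}\label{L: degenerate}
The spectral sequence of $(\mc W_p,D_0)$ with the $I$-adic filtration degenerates at $E_1$. Equivalently, $D_0$ is strict for this finite filtration.
\end{lemma}
\begin{proof}
We may work with stalks at a point of $B$, choose coordinates, assume that $f$ is projective, and treat all $p$ together. The automorphism $c^{-1}s_\pi$ of $\mc E$ commutes with $\db$, and it commutes with $L_j$ because $X_j$ preserves $\pi$. By \eqref{E: s} it carries $-\iota_j$ to $dt_j\wedge$. So, apart from an even regrading, it identifies $(\mc W,D_0)$ with
\begin{equation}\label{E: u=0}
\Bigl(\Lambda[\theta]\otimes\mc E\otimes\C[y],\ \db+\sum y_j\,dt_j\wedge{}+\sum\theta_jL_j\Bigr),
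\end{equation}
filtered by degree in $\theta$.

The Rees complex of the filtered complex $\mc M$ is
$$\mc R=\mc E\otimes\C[y,u],\qquad\delta=\db+u\partial+\sum y_j\,dt_j\wedge.$$
Strictness in Theorem \ref{T: Saito} says that multiplication by $u$ is injective on $H^*(\mc R)$. It follows that $H^*(\mc R)\to H^*(\mc R/u\mc R)$ is surjective. The $L_j$ commute with $\delta$ and with each other, so we can form the complex
\begin{equation}\label{E: Rees}
\Bigl(\Lambda[\theta]\otimes\mc R,\ \delta+\sum\theta_jL_j\Bigr).
\end{equation}
Its reduction modulo $u$ is \eqref{E: u=0}. Filtering by degree in $\theta$ gives a spectral sequence of $\C[u]$-modules with $E_1=\Lambda[\theta]\otimes H^*(\mc R)$.

By \eqref{E: commute} we have $[\delta,\iota_j]=uL_j$. After inverting $u$, the operator $\widehat K=u^{-1}\sum\theta_j\iota_j$ therefore satisfies
$$e^{\widehat K}\,\delta\,e^{-\widehat K}=\delta+\sum\theta_jL_j.$$
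As $e^{\widehat K}$ preserves the filtration and is the identity on the associated graded, the spectral sequence of \eqref{E: Rees} degenerates at $E_1$ once $u$ is inverted. But $E_1$ has no $u$-torsion, and a map into a module with no $u$-torsion vanishes if it vanishes after inverting $u$. So $d_1=0$. Then $E_2=E_1$ has no $u$-torsion, so $d_2=0$, and so on.

Finally, this spectral sequence maps to that of \eqref{E: u=0}, surjectively on $E_1$. By induction on $r$, the map is surjective on $E_r$ and the differential $d_r$ of the target vanishes.
\end{proof}

\subsection{Identification with the perverse filtration}

\begin{theorem}\label{T: MAIN}
Let $f:M\to B$ be a Lagrangian fibration. The inclusion $\mc W_{\le i}\to\mc W$ represents the perverse truncation $\mc P_i\otimes\C\to Rf_*\C$. Consequently, the cup product $\mc P_i\otimes\mc P_j\to Rf_*\Q$ factors through $\mc P_{i+j}$ for all $i$ and $j$.
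\end{theorem}
\begin{proof}
First suppose that $f$ is projective, so that we have the decompositions \eqref{E: decomp}. Give $\mc W_{\le i}$ the filtration induced by $F$. By Lemma \ref{L: degenerate}, truncation of $(\mc W_p,D_0)$ commutes with $\gr_I$. An element of $\mc C'_p$ of degree $a$ contributes to \eqref{E: grI} in degree $a+2p+r$, and
$$a+2p+r\le p+i\quad\Longleftrightarrow\quad a\le i-(p+r).$$
So the subcomplex $\gr_F^k\mc W_{\le i}$ of $\gr_F^k\mc W$ is the weight $k$ part of $\Kos(\tau_{\le i-k}\mc C')$. By part (2) of Theorem \ref{T: wedge}, the composition
\begin{equation}\label{E: comp}
(\mc W_{\le i},F)\longrightarrow(\mc E,F)\longrightarrow\bigoplus_{j\le i}(\mc E_j,F),
\end{equation}
in which the second map is the projection, is an isomorphism on each $\gr_F^k$.

For both the source and the target, $F^0$ is the whole complex up to quasi-isomorphism, and $F^w$ has no cohomology sheaves in degrees $<w$. For the target this holds because it is a filtered direct summand of $\mc E$. The cone of \eqref{E: comp} on $F^0$ is therefore quasi-isomorphic to the cone on $F^w$ for every $w\geq 0$, and so it is acyclic. Thus \eqref{E: comp} is an isomorphism $\mc W_{\le i}\to\mc P_i\otimes\C$.

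Now let $f$ be arbitrary. By what we have shown, $\mc W_{\le i}$ is locally isomorphic to $\mc P_i\otimes\C$. It is therefore constructible and lies in perverse degrees $\le n+i$, so its map to $Rf_*\C$ factors through a unique morphism $g:\mc W_{\le i}\to\mc P_i\otimes\C$. Over an open set where $f$ is projective, the projection in \eqref{E: comp} is a left inverse of $\mc P_i\otimes\C\to Rf_*\C$. So $g$ restricts there to the isomorphism \eqref{E: comp}, and hence $g$ is an isomorphism. This proves the first statement.

By \eqref{E: mult}, the composition
$$\mc P_i\otimes\mc P_j\longrightarrow Rf_*\Q\longrightarrow{}^p\tau_{>n+i+j}Rf_*\Q$$
vanishes after tensoring with $\C$. Any complex of sheaves of rational vector spaces is a direct summand of its complexification, so the composition itself vanishes. This is equivalent to the second statement.
\end{proof}

\begin{corollary}\label{C: base change}
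Let $Z$ be a locally closed subset of $B$. The filtration of $H^*(f^{-1}(Z);\Q)$ by the images of $\H^*(Z;\mc P_i|_Z)$ is multiplicative. In particular, this holds for the cohomology of $M$ and of each fiber of $f$.
\end{corollary}
\begin{proof}
Restrict the factorization of Theorem \ref{T: MAIN} to $Z$ and apply proper base change.
\end{proof}

\section{Multiplicative splittings and Hitchin fibrations}\label{S: split}

In this section $M$ is a smooth Deligne--Mumford stack with quasi-projective coarse space, $B$ is a smooth quasi-projective variety, and $f$ is a projective algebraic morphism that is a Lagrangian fibration.

\begin{theorem}\label{T: split}
Suppose there is a complete algebraic subset $Z\subset M$ such that $H^*(M;\Q)\to H^*(Z;\Q)$ is injective. Then there is a decomposition $H^*(M;\Q)=\bigoplus_iH_i$ into graded Hodge substructures such that
$$P_i=\bigoplus_{j\le i}H_j\qquad\text{and}\qquad H_i\cup H_j\subset H_{i+j}.$$
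\end{theorem}
\begin{proof}
Fix a relatively ample class $\eta$. By the relative hard Lefschetz theorem and Lemma \ref{L: adapted}, the perverse filtration of $H^*(M;\Q)$ has a unique splitting $\bigoplus H_i$ adapted to $\eta$, where $H_i$ is given grading $i-n$. By uniqueness, its complexification is the splitting induced by \eqref{E: decomp}. Let $p_i$ be the projection to $H_i$.

The $P_i$ are mixed Hodge substructures \cite{dCM}, and $\eta$ has type $(1,1)$. So the torus that defines Deligne's bigrading of the mixed Hodge structure preserves the $P_i$ and rescales $\eta$. A grading adapted to $\eta$ is adapted to its nonzero multiples, so by uniqueness this torus commutes with the $p_i$. Thus the $p_i$ are morphisms of mixed Hodge structures.

Choose a smooth projective variety $T$, possibly disconnected, and a morphism $g:T\to M$ with image $Z$. The weights of $H^m(M)$ are at least $m$, while the kernel of $H^m(Z)\to H^m(T)$ has weights less than $m$ \cite[8.2.4, 8.2.5]{De74}. Hence $g^*$ is injective. It now suffices to show that, for $l\ne i+j$, the morphism of mixed Hodge structures
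$$\nu(x\otimes y)=g^*p_l(p_ix\cup p_jy)$$
is zero.

Suppose $x$ and $y$ lie in the steps $F^r$ and $F^s$ of Deligne's Hodge filtration. These steps are defined by logarithmic forms on a compactification, so $x$ and $y$ lift to $\H^*(B;F^r\mc E)$ and $\H^*(B;F^s\mc E)$. The projections act on the filtered complex $(\mc E,F)$, and so $p_l(p_ix\cup p_jy)$ lifts to $\H^*(B;F^{r+s}\mc E)$. By part (1) of Theorem \ref{T: wedge}, this lift has image zero in $H^*(M;\Omega_M^{r+s})$. It therefore comes from $\H^*(B;F^{r+s+1}\mc E)$. Pulling back forms to $T$, we find that $\nu(x\otimes y)\in F^{r+s+1}H^*(T;\C)$.

So $\nu$ raises the Hodge filtration. A morphism of mixed Hodge structures is strict, so it can do this only if it is zero.
\end{proof}

The hypothesis is automatic if $M$ is projective. It also holds if $f$ is \emph{conical}, meaning that $B$ is a vector space and $f$ is equivariant for actions of $\C^*$ with positive weights on $B$. In that case $Rf_*\Q$ is locally constant along the orbits, so $H^*(M;\Q)\cong H^*(f^{-1}(0);\Q)$, and we can take $Z=f^{-1}(0)$.

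\begin{remark}
Let $G$ be a connected reductive group. Consider $G$-Higgs bundles on a smooth projective curve, possibly with Borel reductions and compatible nilpotent residues at marked points. Choose the topological type and the parabolic weights so that every semistable object is stable; generic weights provide such choices for every $G$. After removing the automorphisms coming from the connected center, one obtains a symplectic orbifold, and the Hitchin map is a conical Lagrangian fibration \cite{Hi,Fa}. So Theorems \ref{T: MAIN} and \ref{T: split} apply. They show that the perverse filtration is multiplicative on the cohomology of the moduli space and of every Hitchin fiber, and that on the former it has a multiplicative splitting.
\end{remark}

\appendix
\section{Adapted gradings}

The splitting discussed here is due to Deligne \cite{De94}. We include proofs because we need its compatibility with tensor products.

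We work in a $\Q$-linear additive category. A \emph{grading} of an object $A$ is a finite decomposition $A=\bigoplus A_a$. It determines a filtration by the objects $\bigoplus_{b\le a}A_b$ and an endomorphism $h$ that acts by $a$ on $A_a$. A morphism of graded objects is the sum of its homogeneous components, and it preserves the filtrations when all of these have degree $\le0$.

\begin{definition}
Let $e\in\End(A)$. A grading is \emph{adapted} to $e$ if $e=e_2+\sum_{j\le1}e_j$, with $e_j$ of degree $j$, and there is a $\phi$ of degree $-2$ such that $[e_2,\phi]=h$ and $[\phi,e_j]=0$ for all $j\le1$.
\end{definition}

In this situation $(e_2,h,\phi)$ is an $\sltwo$-triple. Linear functors preserve adapted gradings. In a tensor category, the product of gradings adapted to $e$ and $e'$ is adapted to $e\otimes1+1\otimes e'$, as one sees using $\phi\otimes1+1\otimes\phi'$.

\begin{lemma}\label{L: adapted}
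\begin{enumerate}
\item Let $A$ be graded, and suppose $e=e_2+\sum_{j\le1}e_j$, where $e_2$ belongs to an $\sltwo$-triple $(e_2,h,\phi)$. Then the filtration of $A$ has a unique splitting adapted to $e$.
\item Let $A$ and $A'$ have gradings adapted to $e$ and $e'$. Any morphism $\mu:A\to A'$ that preserves the filtrations and satisfies $e'\mu=\mu e$ is homogeneous of degree $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The spaces $\End(A)$ and $\Hom(A,A')$ are $\sltwo$-modules with finitely many weights, so they are direct sums of finite-dimensional irreducible modules. Each is therefore the direct sum of the image of the raising operator and the kernel of the lowering operator, and the raising operator is injective on negative weights.

We first prove (2). Write $\mu=\sum_{j\le0}\mu_j$. The degree $2$ part of $e'\mu=\mu e$ says that $\mu_0$ is killed by the raising operator. As it has weight $0$, it is also killed by the lowering operator. Suppose $\mu\ne\mu_0$, and let $j<0$ be maximal with $\mu_j\ne0$. The part of the equation in degree $j+2$ is
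$$(e_2'\mu_j-\mu_je_2)+(e'_{j+2}\mu_0-\mu_0e_{j+2})=0.$$
The first term is in the image of the raising operator and the second is killed by the lowering operator, so both vanish. Then $\mu_j=0$, a contradiction.

Uniqueness in (1) follows by applying (2) to the identity. For existence, suppose $[\phi,e_l]=0$ for $j<l\le1$. Write $e_j=[e_2,x]+z$, where $x$ has degree $j-2<0$ and $[\phi,z]=0$. Conjugating $e$ by $1+x$ leaves its components of degree $>j$ unchanged and replaces $e_j$ by $z$. After finitely many such steps we obtain an automorphism $v$, equal to the identity plus terms of negative degree, such that the given grading is adapted to $vev^{-1}$. The grading $\bigoplus v^{-1}A_a$ is then adapted to $e$.
\end{proof}

In our applications $e$ shifts cohomological degree and Hodge filtration. The elements $x$ in the proof can be chosen to shift neither, so the adapted grading is a decomposition in the usual sense.

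\end{document}
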